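# Every lower semicomputable number is the quantum value of a nonlocal game

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which real numbers are quantum values of nonlocal games. They are exactly the lower semicomputable numbers in $[0,1]$, and all of them occur with one fixed number of questions and two answers. In particular, a single game can have an uncomputable value, such as Chaitin's $\Omega$. We also construct a single game on which the Navascués–Pironio–Acín hierarchy has no computable rate of convergence, and we show that every enumerable compact convex set is an affine image of a face of a quantum correlation set.

## 1. Introduction

A *game* has two players, finite question and answer sets, a rational question distribution and a $0/1$ predicate. Its quantum value $\omega_q$ is the supremum of the winning probability over finite-dimensional entangled strategies. Its commuting value $\omega_{qc}$ is the supremum over commuting-operator strategies.

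A real number is *left-c.e.*, or lower semicomputable, if it is the limit of a computable increasing sequence of rationals. *Right-c.e.* numbers are defined with decreasing sequences. A number is computable exactly when it is both.

Searching through strategies shows that $\omega_q$ is left-c.e. The semidefinite hierarchy of [NPA, DLTW] shows that $\omega_{qc}$ is right-c.e. Pironio, Navascués and Acín [PNA] extended this hierarchy to all Archimedean noncommutative polynomial optimization problems. They observed that it usually converges fast, and left its speed open.

### Previous results

- Deciding whether $\omega_q=1$ is undecidable [Slo], and in fact $\Pi_2$-complete [MNY].
- No algorithm approximates $\omega_q$ for all games ($\mathrm{MIP}^*=\mathrm{RE}$ [JNVWY]). The same holds for $\omega_{qc}$ ($\mathrm{MIP}^{co}=\mathrm{coRE}$ [Lin]).
- In a fixed scenario, exact membership in the quantum set can be undecidable [FMS], and the set need not be semialgebraic [GJL]. The two models differ already with eight binary questions [GYZ].
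- The hierarchy need not terminate [F+], even in the simplest Bell scenario [Cha, Pak].

These undecidability results concern infinite families of instances. They leave open the possibility that every individual game has a computable value. I know of no earlier game whose value was proved uncomputable.

### New results

**Theorem 1.** There is an integer $N$ such that the following are equivalent for $\alpha\in[0,1]$:

1. $\alpha$ is left-c.e.;
2. $\alpha=\omega_q(G)$ for some game $G$;
3. $\alpha=\omega_q(G)$ for some game $G$ with $N$ questions and two answers per player.

For the game of value $\Omega$, no computable sequence of upper bounds converges to the value. No computable function bounds the dimension needed to come within $1/n$ of it.

Theorem 1 follows from a geometric statement. A *Bell functional* with $N$ measurements is an expression $\sum_{i,j=0}^N\beta_{ij}\langle A_iB_j\rangle$ with rational coefficients. Here $A_0=B_0=1$, and the other operators are *symmetries*, that is, self-adjoint unitaries. Let $\mathcal Q_q$ be the closure of the set of finite-dimensional tables $(\langle A_iB_j\rangle)$, and let $\mathcal Q_{qc}$ be the set of commuting-operator tables. Write $\omega_t(\beta)=\max_{\mathcal Q_t}\beta$.

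Call a compact set *enumerable* if it is the closed convex hull of a computable sequence of rational points.

**Theorem 2.** For every $d$ there is $N(d)$ with the following property. For every enumerable $K\subset\mathbb R^d$ there are Bell functionals $\beta=(\beta_1,\dots,\beta_d)$ and $\Pi$, with $N(d)$ measurements, such that
$$\operatorname{dist}(\beta,K)\le\Pi\quad\text{on }\mathcal Q_q,$$
and $\beta$ maps the face $\{\Pi=0\}$ of $\mathcal Q_q$ onto $K$. Consequently,
$$\omega_q(c\cdot\beta-\lambda\Pi)=\max_{x\in K}c\cdot x\qquad\text{whenever }\lambda\ge|c|.$$

**Theorem 3.**

(a) For every computably enumerable (c.e.) set $W$ there is a game whose commuting value is Turing equivalent to $W$. It has two answers and a number of questions independent of $W$.

(b) The optimal values $p^\star$ of the Archimedean minimization problems of [PNA] with rational coefficients are exactly the left-c.e. reals.

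Take $W$ undecidable in (a). For this one game and every computable sequence of rationals $\varepsilon_k\to0$, the error of level $k$ of the hierarchy exceeds $\varepsilon_k$ for infinitely many $k$. Otherwise the value would be computable.

### Method and credit

The players hold the binary digits of a number $x$ and are paid $x$. For every $k$ they must certify that the first $k$ digits are admissible, using a game from [JNVWY]. There are two difficulties.

First, infinitely many tests must be enforced by finitely many relations, with only polynomial loss. Theorem 4.1 does this. It is an analogue of Higman's embedding theorem [Hig] with the quantitative control of [BORS], a tool brought to this subject in [MSZ]. We need a version that preserves approximability by matrices, so we give a direct construction.

Second, violating a constraint by $\delta$ costs order $\delta^2$ but normally gains order $\delta$. No finite penalty then gives the exact value. We cancel the first-order gain with Lagrange multipliers, as in exact augmented Lagrangians [DG]. The multipliers are infinite series, and a second use of Theorem 4.1 forces the players to supply them.

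Theorem 1 is analogous to the classification of entropies of tilings in [HM].

## 2. Presentations and defects

A *tracial algebra* is a separable von Neumann algebra with a faithful normal tracial state $\tau$. It is *embeddable* if it embeds in a tracial ultraproduct of matrix algebras. Embeddability passes to countable tensor products and to separable subalgebras of ultraproducts. It also passes to free products amalgamated over a hyperfinite subalgebra [BDJ].

An *enlargement* of $M$ is a tracial algebra containing $M$, with the same trace on $M$, that is embeddable if $M$ is. An example is $M\otimes\mathcal R$, where $\mathcal R$ is the hyperfinite $\mathrm{II}_1$ factor.

For a finite set $S$ of symbols, let $\mathcal P(S)$ be the $\mathbb Q$-algebra they generate subject to $s^2=1$. Its involution reverses products.

- A *word* is a product of symbols.
- A *monomial* is a product of factors $s$, $(1\pm s)/2$, $1/2$ and $-1$. Its length is the number of factors.
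- A *presentation* $(S,\mathsf R)$ has a finite set $\mathsf R\subset\mathcal P(S)$ of relations. We always close $\mathsf R$ under $*$.
- A *solution* assigns symmetries in a tracial algebra to the symbols so that all relations vanish.
- A *derivation* of $p$ is an identity $p=\sum_iu_ir_iv_i$, with monomials $u_i,v_i$ and $r_i\in\mathsf R$. Its size is its total length.

A *strategy* on $S$ consists of a vector $\psi$ and symmetries $s^A,s^B$ for $s\in S$, with all of Alice's operators commuting with all of Bob's. Every strategy has *type $qc$*. Finite-dimensional tensor-product strategies also have *type $q$*. The vector is a unit vector except in Lemmas 2.1 and 6.1, which are homogeneous.

Extend $p\mapsto p^A$ multiplicatively and $p\mapsto p^B$ anti-multiplicatively. Write $\langle T\rangle=\langle\psi,T\psi\rangle$. The *defect* of the strategy is
$$\delta=\max\big\{\|(s^A-s^B)\psi\|,\ \|r^A\psi\|\ :\ s\in S,\ r\in\mathsf R\big\}.$$

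A solution in $M$ gives a *standard strategy* of defect zero, namely left and right multiplication on $L^2(M)$ with $\psi=1$. If $M$ is embeddable, its table lies in $\mathcal Q_q$: approximate the symmetries by matrices and use maximally entangled states.

**Lemma 2.1.** Let $u,v$ be monomials of length at most $\ell$, and let $r\in\mathsf R$. Then:

1. $\|(u^A-u^B)\psi\|\le\ell\delta$;
2. $\|(urv)^A\psi\|\le C(\ell+1)\delta$;
3. the numbers $\langle(urv)^A\rangle$, $\langle r^A(vu)^B\rangle$ and $\langle(rvu)^A\rangle$ differ by at most $C(\ell+1)^2\delta^2$.

The constant $C$ depends only on $|r|$, the sum of the absolute values of the coefficients of $r$.

*Proof.* Every factor $f$ evaluates to a contraction, and
$$(fu)^A-(fu)^B=f^A(u^A-u^B)+u^B(f^A-f^B).$$
This gives (1) by induction.

Now write $v^A\psi=v^B\psi+e$ and $(u^*)^A\psi=(u^*)^B\psi+e'$, with $\|e\|,\|e'\|\le\ell\delta$. The vectors $r^Av^B\psi$ and $(r^*)^A(u^*)^B\psi$ have norm at most $\delta$. This gives (2). Expanding $\langle(u^*)^A\psi,r^Av^A\psi\rangle$ gives the first comparison in (3). The second follows from (1) and $\|(r^*)^A\psi\|\le\delta$. ∎

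In particular, a derivation of $p$ of size $T$ gives $\|p^A\psi\|=O(T\delta)$.

The next lemma is a form of the fact that five projections can sum to any scalar in an interval [KRS].

**Lemma 2.2.** Given countably many self-adjoint contractions in $M$, there is an enlargement in which each is a sum of five symmetries.

*Proof.* First take a scalar $y=2p-1$. On $[0,1)=\mathbb R/\mathbb Z$, put $h(t)=\{t\}-\frac12$. Then
$$y=\big(2\cdot1_{[1-p,1)}(t)-1\big)+2h(t+p)-2h(t).$$
The two sawtooth functions are odd under $t\mapsto-2p-t$ and $t\mapsto-t$ respectively. Pass to the crossed product by the infinite dihedral group acting through these reflections. It is hyperfinite, so it embeds in $\mathcal R$. If a symmetry $r$ anticommutes with $h$, then $2h$ is the sum of the two symmetries $h\pm r\sqrt{1-h^2}$. This proves the scalar case.

If $y$ has finite spectrum, apply the scalar case under each spectral projection, in $M\otimes\mathcal R$. In general, approximate in norm and pass to an ultrapower of $M\otimes\mathcal R$. ∎

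An *operator variable* is an expression
$$(s_1+\dots+s_5)+s_6s_7s_8\,(s_9+\dots+s_{13})$$
in thirteen new symbols. It always has norm at most $10$. The product of the three Pauli matrices is $i$, so in an enlargement it can take any prescribed contraction as its value.

## 3. Storing a table in finitely many operators

Fix a finite alphabet $\Sigma$.

**Lemma 3.1.** There are a finite set $\mathcal T$ of symbols, two symbols $U,U'\in\mathcal T$, words $\gamma_a,\gamma'_a$ for $a\in\Sigma$, and a word $\Phi(y,y')$ in $y,y'$ and $\mathcal T$, with the following property. Define
$$U_\emptyset=U,\qquad U'_\emptyset=U',\qquad U_{aw}=\gamma_aU_w\gamma_a^{-1},\qquad U'_{aw}=\gamma'_aU'_w\gamma_a'^{-1}.$$
For every family of symmetries $(z_w)_{w\in\Sigma^*}$ in $M$, one can assign symmetries to $\mathcal T$ in an enlargement so that $\Phi(U_w,U'_w)=z_w$ for all $w$.

*Proof.* Let $\Lambda$ be the free product of groups of order two with generators $\lambda$ and $\lambda_a$, $a\in\Sigma$. Put $g_\emptyset=1$ and $g_{aw}=\lambda_a\lambda g_w$. These elements are distinct. Set $z_g=z_w$ if $g=g_w$, and $z_g=1$ for all other $g$.

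We first find an enlargement with unitaries $u_g$ and $v_g=u_gz_g$, and with unitary representations $\pi,\pi'$ of $\Lambda$, such that
$$\pi(g)u_h\pi(g)^*=u_{gh},\qquad\pi'(g)v_h\pi'(g)^*=v_{gh}.$$

*General $M$.* Adjoin Haar unitaries $u_g$, free from each other and from $M$. The $v_g$ have the same freeness property, since substituting $u_gz_g$ for $u_g$ sends reduced words to reduced words. Together with $M$, the two families generate the same algebra. Shifting either family while fixing $M$ is therefore a trace-preserving action of $\Lambda$. Take the crossed product by $\Lambda*\Lambda$.

*Embeddable $M$.* Lifting the $z_g$ to unitary matrices and taking an ultraproduct, we may assume $M=M_n(\mathbb C)$. Let the $u_g$ be the coordinate functions on $X=U(n)^\Lambda$ with Haar measure. The $v_g$ are another system of independent Haar coordinates on $X$. The two shifts give a measure-preserving action of $\Lambda*\Lambda$. Use
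$$\big(L^\infty(X)\rtimes(\Lambda*\Lambda)\big)\otimes M_n(\mathbb C).$$
The crossed product is a free product of hyperfinite algebras $L^\infty(X)\rtimes\mathbb Z_2$, amalgamated over $L^\infty(X)$. Hence it is embeddable.

Now pass to $4\times4$ matrices. Put $\gamma_a=\pi(\lambda_a)\pi(\lambda)$, $\gamma'_a=\pi'(\lambda_a)\pi'(\lambda)$, and
$$U=\begin{pmatrix}0&u_1\\u_1^*&0\end{pmatrix}\oplus1\oplus1,\qquad U'=\begin{pmatrix}0&v_1\\v_1^*&0\end{pmatrix}\oplus1\oplus1.$$
Then $D=U_wU'_w=\operatorname{diag}(z',z_w,1,1)$, where $z'$ is conjugate to $z_w$ and so $z'^2=1$. Let $\kappa,\kappa'$ be the permutation matrices of $(23)$ and $(12)(34)$. We get $E=D\kappa D\kappa=\operatorname{diag}(1,z_w,z_w,1)$ and $E\kappa'E\kappa'=z_w\otimes1$. This last word is $\Phi$. ∎

## 4. Compiling infinitely many relations

A *stream* consists of:

- a finite set $S$ of parameters;
- finitely many *templates*, which are noncommutative polynomials over $\mathbb Z[1/2]$ in the parameters and some placeholders;
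- a Turing machine that runs forever and prints relations.

Each printed relation is a template whose placeholders are filled by variables $z_w$, named by binary strings. A solution assigns symmetries to the parameters and variables so that all printed relations vanish.

**Theorem 4.1.** For every stream there are a presentation $(S',\mathsf R)$ with $S\subset S'$, and words $\hat z_w$ of length $O(|w|+1)$, with the following properties.

(a) Every solution of the stream extends, in an enlargement, to a solution of $\mathsf R$ with $\hat z_w=z_w$.

(b) Suppose $r$ is printed by time $t$, and let $\hat r$ be obtained by substituting $\hat z_w$ for $z_w$. A derivation of $\hat r$ can be computed in time $\operatorname{poly}(t)$. The same holds for $\hat z_w^2-1$ whenever $z_w$ occurs in $r$.

*Proof.* We may assume that the stream prints $z_w^2-1$ for each variable it uses.

Apply Lemma 3.1 with $\Sigma=\{0,1,\#\}$. The intended table has entry $z_w$ at address $\#w$, entry $+1$ at $0w$, and entry $-1$ at $1w$. Put $\hat z_w=\Phi(U_{\#w},U'_{\#w})$. We call the symbols in $S\cup\mathcal T$ *constants*.

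**The machine.** Simulate the stream, with polynomial slowdown, by a deterministic machine with finitely many stacks over $\Sigma$. Each state executes one of the following instructions:

- *push* or *pop* a specified letter on a specified stack;
- *read* the top bit of a stack and branch on it;
- *check* a template at the table entries addressed by specified stacks;
- pay a *toll*.

Checks and tolls do not affect the run. For each printed relation, the machine loads the addresses and checks the template.

Standard programming lets us assume the following. All pops and reads are legal. After a bit $a$ is pushed, and before that stack is used again, the machine checks that the entry it addresses is $(-1)^a$. Consecutive states differ. The initial state occurs only at time $0$, when the stacks are empty.

Finally, add a binary counter of the simulated instructions, and pay two tolls whenever it gains a digit. There are $O(j2^j)$ steps during which the counter has $j$ digits. So the number $n(t)$ of tolls before time $t$ satisfies
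$$n(t)=O(\log(t+2)),\qquad\sum_t2^{-n(t)}<\infty.\tag{1}$$
Let $q_t$ be the state at time $t$, and let $w_i(t)$ be the content of stack $i$.

**The presentation.** Add *register* symbols $R_i,R'_i$ for each stack. Add *clock* symbols giving symmetries $T_q^0,T_q^1,F_j$ and projections $Q_q,P,E_j$. A projection means $(1+s)/2$ for a symbol $s$. The index $j$ has a finite range, fixed below.

The *moves* of a toll state $q$ are $T_q^0P$ and $T_q^1(1-P)$. Any other state has the single move $T_q^0$. In both cases the moves $K$ satisfy $\sum_KK^*K=1$ identically. Impose these relations.

1. Constants commute with clock symbols.
2. $(R_i-U)Q_{q_0}=0$, and likewise with primes.
3. For each state $q$, move $K$ and possible successor $q'$,
$$R_iQ_{q'}KQ_q=Q_{q'}KQ_q\,\gamma R_i\gamma^{-1},$$
and likewise with primes. Here $\gamma=\gamma_a$ if $q$ pushes $a$ on stack $i$, $\gamma=\gamma_a^{-1}$ if it pops $a$ from that stack, and $\gamma=1$ otherwise.
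4. If $q$ checks $p$, then $p(\Phi(R_1,R'_1),\Phi(R_2,R'_2),\dots)\,Q_q=0$.
5. If $q$ is not a read and has successor $q'$, then $(1-Q_{q'})KQ_q=0$ for each move $K$. If $q$ reads stack $i$ and goes to $q^a$ on bit $a$, then
$$(1-Q_{q^a})K\big(1+(-1)^a\Phi(R_i,R'_i)\big)Q_q=0.$$
6. $\sum_jF_jQ_{q_0}F_jE_j=1$.

**Proof of (a).** Realize the table in an enlargement $M'$. By (1), $\mathcal R$ has a partition of unity $(e_t)$ with $\tau(e_t)$ proportional to $2^{-n(t)}$. In $M'\otimes\mathcal R$ set
$$Q_q=\sum_{q_t=q}e_t,\qquad R_i=\sum_tU_{w_i(t)}\otimes e_t,\qquad R'_i=\sum_tU'_{w_i(t)}\otimes e_t.$$

Let $P\in\mathcal R$ cut every $e_t$ in half. For all $t$ with $q_t=q$, let $T_q^a$ exchange $e_{t+1}$ with $e_t$, or with the appropriate half of $e_t$ if $q$ is a toll. These exchanges are disjoint because consecutive states differ. Relations 1–5 now hold.

For relation 6, take a finite partition of unity $(E_j)$ in $\mathcal R$ with $E_1=e_0$ and $\tau(E_j)\le\tau(e_0)$. Let $F_1=1$. For $j>1$, let $F_j$ exchange $E_j$ with a subprojection of $e_0$.

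**Proof of (b).** A *path* of length $t$ is a monomial
$$L_t=Q_{q_t}K_{t-1}Q_{q_{t-1}}\cdots K_0Q_{q_0},$$
where $K_s$ is a move of $q_s$. By (1) there are $\operatorname{poly}(t)$ paths. Write $\equiv$ when a derivation of the difference can be computed in time $\operatorname{poly}(t)$.

First,
$$R_iL_t\equiv L_tU_{w_i(t)},\qquad R'_iL_t\equiv L_tU'_{w_i(t)}.\tag{2}$$
This follows by induction from relations 1–3. Each step uses the induction hypothesis once, together with $O(t)$ further relations.

If $p$ is checked at time $s$, then (2) and relation 4 give $L_s\hat p\equiv0$. Here $\hat p$ is $p$ evaluated at the table words addressed at that time. Multiplying on the left gives
$$L_t\hat p\equiv0\qquad(t\ge s).\tag{3}$$

Next, every *leak* $N_t=(1-Q_{q_{t+1}})K_tL_t$ satisfies $N_t\equiv0$. If $q_t$ is not a read, this is relation 5. Suppose it reads the bit $a$ on stack $i$. The same address was checked when that bit was pushed. So (3) and (2) give
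$$L_t\equiv\tfrac12\big(1+(-1)^a\Phi(R_i,R'_i)\big)L_t,$$
and relation 5 applies. This derivation uses no earlier leak, so its size stays polynomial.

Since $\sum_KK^*K=1$, we have the identity
$$Q_{q_0}=\sum L_t^*L_t+\sum_{s<t}\sum N_s^*N_s,$$
where the unlabelled sums run over all choices of moves. Hence $Q_{q_0}\hat r\equiv0$ for every $r$ checked by time $t$. Relations 6 and 1 now give
$$\hat r\equiv\sum_jF_jQ_{q_0}\hat rF_jE_j\equiv0.\qquad∎$$

**Corollary 4.2.** Let $m_k\in\mathcal P(S)$ be sums of monomials, computable in time $\operatorname{poly}(k)$. There are a presentation $(S',\mathsf R)$ with $S\subset S'$ and an element $\hat M\in\mathcal P(S')$ such that every strategy of defect $\delta$ satisfies
$$\Big\|\Big(\hat M^A-\sum_{k\ge1}2^{-k}m_k^A\Big)\psi\Big\|\le C\delta.$$
Every assignment of symmetries to $S$ extends to a solution in an enlargement.

*Proof.* Let $m_l$ have $n_l$ terms. Put $a_k=2^{\lfloor k/2\rfloor-c}$, with the integer $c\ge0$ so large that $a_k\sum_{l\ge k}2^{-l}n_l\le1$ for all $k$.

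Use operator variables $Y_k$ with intended values $a_k\sum_{l\ge k}2^{-l}m_l$. Print the equations
$$Y_k=a_k2^{-k}m_k+(a_k/a_{k+1})Y_{k+1}.$$
Break each into $\operatorname{poly}(k)$ steps of the forms $Y=1$, $Y'=fY$ and $Y''=Y+Y'$, where $f$ is a single factor or $1$. All intended intermediate values are contractions, so the stream is solvable.

Apply Theorem 4.1. Each step holds on $\psi$ up to $\operatorname{poly}(k)\delta$. The errors add, because the factors are contractions. Divide the $k$-th equation by $a_k$ and sum over $k$. Since $\|\hat Y_k^A\|\le10$ and $\sum_k\operatorname{poly}(k)/a_k<\infty$, we can take $\hat M=\hat Y_1/a_1$. ∎

## 5. From presentations to Bell functionals

A *linear form* is a rational combination of $1$ and the symbols. Correlations can enforce linear relations, as in [DPP]. For a linear form $L$, define the Bell functionals
$$\Pi_0=\sum_s\big(2-2\langle s^As^B\rangle\big),\qquad\Pi_L=2\langle L^AL^B\rangle+|L|^2\Pi_0.$$
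Then $\Pi_0=\sum_s\|(s^A-s^B)\psi\|^2$, and
$$\|L^A\psi\|^2+\|L^B\psi\|^2=2\langle L^AL^B\rangle+\|(L^A-L^B)\psi\|^2\le\Pi_L.\tag{4}$$
Both functionals vanish on a standard strategy with $L=0$.

**Lemma 5.1.** Given finitely many $p\in\mathcal P(S)$, there are a presentation $(S',\mathsf L)$ whose relations are linear forms, and a word $J$, with the following properties.

- Modulo the ideal generated by $\mathsf L$, each $p$ equals $x+Jy$ for linear forms $x,y$. If $p=p^*$, we can take $y=0$.
- Every assignment of symmetries to $S$ extends, in an enlargement, to a solution of $\mathsf L$ with $J=i$.

*Proof.* We repeatedly adjoin symbols with specified intended values, together with linear relations that these values satisfy. In this proof $\equiv$ means equality modulo the resulting ideal.

*Commutation.* Suppose the intended values of the symbols $a,b$ commute. Adjoin $c$, intended to be $ab$. For each $\epsilon,\eta=\pm1$, adjoin a symbol equal to $\frac12(1+\epsilon a+\eta b+\epsilon\eta c)-1$. Squaring gives
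$$\epsilon(\{b,c\}-2a)+\eta(\{a,c\}-2b)+\epsilon\eta(\{a,b\}-2c)\equiv0,$$
where $\{a,b\}=ab+ba$. So each bracket vanishes. Since $a$ commutes with $\{a,b\}$, we get $ac\equiv ca\equiv b$. Hence $ab\equiv ba\equiv c$.

*Anticommutation.* Suppose the intended values anticommute. Adjoin a symbol equal to $(3a+4b)/5$. Squaring gives $\{a,b\}\equiv0$.

*Squares.* Let $x$ be a linear form, scaled so that $|x|\le1$. By Lemma 2.2, adjoin linear forms $y,z$ with intended values $(1+x^2)/2$ and $\sqrt{1-y^2}$. Adjoin Pauli matrices $\sigma_1,\sigma_2,\sigma_3$ in a new tensor factor. Enforce their anticommutation, and their commutation with the symbols in $x,y,z$. The expressions
$$y\sigma_1+z\sigma_2,\qquad(y-1)\sigma_1+z\sigma_2+x\sigma_3$$
are now congruent to linear forms, and their intended values are symmetries. Adjoin symbols equal to them.

Subtract their squares and average over conjugation by $1,\sigma_1,\sigma_2,\sigma_3$. This removes all cross terms and leaves $x^2\equiv2y-1$.

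*General products.* Call an element *reachable* if finitely many such steps make it congruent to a linear form. By polarization, reachable elements are closed under anticommutators.

Begin by adjoining Pauli matrices $\tau_1,\tau_2,\tau_3$ that commute with $S$, and put $J=\tau_1\tau_2\tau_3$. Then $J^2\equiv-1$ and $J^*\equiv-J$, and $J$ commutes with $S$ and the $\tau_i$. Let $x,y$ be reachable elements of the algebra generated by $S$ and $J$. Then $x\tau_1$ and $y\tau_2$ are reachable, and hence so is
$$\{\{x\tau_1,y\tau_2\},\tau_3\}\equiv2J[x,y].$$
We also have $2xy\equiv\{x,y\}-J\cdot J[x,y]$. By induction, every $p\in\mathcal P(S)$ is congruent to $x+Jy$ with $x,y$ reachable elements of that algebra. Then $p^*\equiv x-Jy$, which gives the claim for $p=p^*$. ∎

**Proposition 5.2.** Let $(S,\mathsf R)$ be a presentation, and let $p_1,\dots,p_d\in\mathcal P(S)$. There are Bell functionals $\beta_1,\dots,\beta_d,\Pi$ on a larger set of symbols such that every strategy satisfies
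$$\delta^2\le\Pi,\qquad\big|\beta_i-\operatorname{Re}\langle p_i^A\rangle\big|\le\Pi,$$
where $\delta$ is the defect for $(S,\mathsf R)$. Every solution of $\mathsf R$ extends, in an enlargement, to a standard strategy with $\Pi=0$.

*Proof.* We may assume $p_i=p_i^*$. Apply Lemma 5.1 to the $p_i$ and to the relations. For each relation $r\equiv x+Jy$, add $x$ and $y$ to $\mathsf L$. They vanish in the intended extension of a solution, since there $J=i$.

Now $\mathsf R$ lies in the ideal of $\mathsf L$. Also $p_i=\ell_i+\sum c\,uLv$, a finite sum with a linear form $\ell_i$, rationals $c$, words $u,v$ and $L\in\mathsf L$. Let $\delta'$ be the defect for $\mathsf L$. Lemma 2.1(3) gives
$$\langle p_i^A\rangle=\langle\ell_i^A\rangle+\sum_L\langle L^Am_{i,L}^B\rangle+O(\delta'^2)$$
for some polynomials $m_{i,L}$. Taking real parts, we may assume they are self-adjoint.

Apply Lemma 5.1 again to make each $m_{i,L}$ congruent to a linear form $\ell_{i,L}$, and include the new symbols and relations in $\delta'$. Both $L^A\psi$ and $(m_{i,L}-\ell_{i,L})^B\psi$ have norm $O(\delta')$. Therefore the Bell functional
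$$\beta_i=\langle\ell_i^A\rangle+\sum_L\langle L^A\ell_{i,L}^B\rangle$$
equals $\langle p_i^A\rangle+O(\delta'^2)$.

By (4), we can take $\Pi$ to be a large multiple of $\Pi_0+\sum_L\Pi_L$, summed over all the linear relations. ∎

## 6. Small presentations for large games

A family of games $(G_w)_{w\in\{0,1\}^*}$ is *efficient* if it is given by polynomial-time algorithms $f,g,D$ and a polynomial $m=m(|w|)$ as follows. The referee draws $\rho\in\{0,1\}^m$ uniformly and asks the $m$-bit questions $f(w,\rho)$ and $g(w,\rho)$. The $m$-bit answers $a,a'$ win if $D(w,\rho,a,a')=1$.

Call a game *$qc$-perfect* if there are projective measurements $(A^x_a)$ and $(B^y_{a'})$ in one tracial algebra such that:

- any two measurements that are asked together commute;
- $A^x_aB^y_{a'}=0$ whenever these answers lose.

Call it *$q$-perfect* if the algebra can be chosen embeddable.

These games have exponential size. We replace them by presentations of polynomial size, with polynomial loss.

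For symbols $s_1,\dots,s_j$ and $v\in\{0,1\}^j$, put
$$E_v=\frac{1+(-1)^{v_j}s_j}{2}\cdots\frac{1+(-1)^{v_1}s_1}{2}.$$
These operators describe measuring the symbols in order, and $\sum_vE_v^*E_v=1$. The *weight* of the outcome $v$ is $\|E_v^A\psi\|^2$.

**Lemma 6.1.** Consider a presentation with $n$ symbols whose relations are instances of fixed templates and include all $[s_i,s_l]$. In a strategy of defect $\varepsilon$, each of the following sums is at most $\operatorname{poly}(n)\varepsilon^2$:

1. $\sum_v\|(p^A-p(v))E_v^A\psi\|^2$, where $p$ is a template in the $s_i$, or a single $s_i$, and $p(v)$ is its value at $s_i=(-1)^{v_i}$;
2. $\sum_v\|r^AE_v^A\psi\|^2$, where $r$ is a relation;
3. $\sum_v\|(c^A-c^B)E_v^A\psi\|^2$, where $c$ is a symbol such that all $[c,s_i]$ are relations.

Consequently, the outcomes that violate some relation among the $s_i$ have total weight at most $\operatorname{poly}(n)\varepsilon^2$.

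*Proof.* Expand $E_v=2^{-j}\sum_{T\in\{0,1\}^j}(-1)^{v\cdot T}s_T$, where $s_T$ is the ordered product. For any vectors $\eta_T$, Parseval's identity gives
$$\sum_v\Big\|2^{-j}\sum_T(-1)^{v\cdot T}\eta_T\Big\|^2\le\max_T\|\eta_T\|^2.\tag{5}$$

For (1) with $p=s_i$, take $\eta_T=(s_is_T-s_{T\oplus e_i})^A\psi$. Longer terms of $p$ are treated in the same way. For (2), take $\eta_T=(rs_T)^A\psi$. For (3), take
$$\eta_T=[c,s_T]^A\psi+s_T^A(c^A-c^B)\psi.$$
In each case Lemma 2.1 gives $\|\eta_T\|\le\operatorname{poly}(n)\varepsilon$. The last assertion follows from (1) and (2). ∎

**Proposition 6.2.** There is a finite list of templates with the following property. For every efficient family, one can print in time $\operatorname{poly}(k)$ a presentation $\mathsf S_k$ built from these templates, with symbols including $b_1,\dots,b_k$, such that for $t\in\{q,qc\}$:

(a) If $|w|=k$ and $G_w$ is $t$-perfect, then $\mathsf S_k$ has a solution with $b_i=(-1)^{w_i}$. It is embeddable if $t=q$.

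(b) In a strategy of type $t$ and defect $\varepsilon$, let $\mu(w)$ be the weight of $w$ when Alice measures $b_1,\dots,b_k$ in order. Then
$$\Big|\langle b_k^A\rangle-\sum_w\mu(w)(-1)^{w_k}\Big|\le\operatorname{poly}(k)\varepsilon^2,$$
$$\sum_w\mu(w)\big(1-\omega_t(G_w)\big)\le\operatorname{poly}(k)\varepsilon^2.$$

*Proof.* A symbol $s$ represents the bit $(1-s)/2$. There are three groups of symbols.

*Classical symbols.* These are the $b_i$, the random bits $Z_1,\dots,Z_m$, the $2m$ answer bits, and the gates of circuits computing $f,g,D$. They commute pairwise, each gate has its correct value, and $D$ outputs $1$.

*Tables and cursors.* Each answer bit has its own copy of $\mathcal T$ from Lemma 3.1, with $\Sigma=\{0,1\}$, and its own symbols $C_0,\dots,C_m,C'_0,\dots,C'_m$. Let $x_1,\dots,x_m$ be the symbols carrying that player's question. Impose
$$C_0=U,\qquad C_j=\sum_{a=0,1}\gamma_aC_{j-1}\gamma_a^{-1}\,\frac{1+(-1)^ax_j}{2},$$
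and likewise with primes. The answer symbol equals $\Phi(C_m,C'_m)$. All table and cursor symbols commute with the $b_i$ and $Z_j$.

*Flips.* For each $j\le m$, a symbol $X_j$ anticommutes with $Z_j$. It commutes with the other $Z_l$, with the $b_i$, and with the table symbols.

**Proof of (a).** Store the observables for the answer bits in the tables, using the reversed question as the address. Tensor with $m$ qubits carrying the $Z_j$ and $X_j$. Define the cursors, answers and gates separately on each joint eigenspace $Z=\rho$. The answer bits commute there, and $D$ outputs $1$, because the game is $t$-perfect.

**Proof of (b).** Write $\lesssim$ for inequality up to a factor $\operatorname{poly}(k)$.

Lemma 6.1(1) and (3) give
$$\sum_w\|(b_k^B-(-1)^{w_k})E_w^A\psi\|^2\lesssim\varepsilon^2.$$
So Bob's measurement of $b_k$ disagrees with $w_k$ with probability $\lesssim\varepsilon^2$. It disagrees with a direct measurement of $b_k^A$ with probability at most $\varepsilon^2/4$. This proves the first inequality.

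For the second we extract measurements for the game. Substituting the bits of a question $x$ into the cursor relations produces words $\alpha_{x,1},\dots,\alpha_{x,m}$ in Alice's table symbols. Put
$$F^x_a=\prod_i\frac{1+(-1)^{a_i}\alpha_{x,i}}2,$$
and define $F'^y_{a'}$ in the same way from Bob's tables. For any unitary $u$, the operators $(1\pm u)/2$ are the Kraus operators of a measurement. So $(F^x_a)^A$ and $(F'^y_{a'})^B$ define measurements for the two players.

For a vector $\eta$, let
$$\operatorname{Loss}_{w,\rho}(\eta)=\sum_{D(w,\rho,a,a')=0}\big\|(F^{f(w,\rho)}_a)^A(F'^{g(w,\rho)}_{a'})^B\eta\big\|^2.$$
By the definition of the value,
$$2^{-m}\sum_\rho\operatorname{Loss}_{w,\rho}(\eta)\ge\big(1-\omega_t(G_w)\big)\|\eta\|^2.\tag{6}$$

Let $\eta_{w,\rho}$ be the unnormalized vector obtained when Alice measures the $b_i$ and then the $Z_j$. We claim that
$$\sum_{w,\rho}\operatorname{Loss}_{w,\rho}(\eta_{w,\rho})\lesssim\varepsilon^2.\tag{7}$$

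Fix $h=(w,\rho)$. Delete the flips from the presentation, and add the relations $b_i=(-1)^{w_i}$ and $Z_j=(-1)^{\rho_j}$. Let $\varepsilon_h$ be the defect for this presentation when $\psi$ is replaced by $\eta_h$. Lemma 6.1 gives $\sum_h\varepsilon_h^2\lesssim\varepsilon^2$.

Now measure all classical symbols on $\eta_h$, answers first. Outside a set of weight $\lesssim\varepsilon_h^2$, the outcome satisfies every classical relation. It then has the correct questions and winning answers.

By Lemma 6.1(1) and (3), each question symbol therefore acts on $\eta_h$ as its correct scalar, with error $\lesssim\varepsilon_h$. By the cursor relations and Lemma 2.1, each answer symbol acts on $\eta_h$ as the corresponding word $\alpha_{x,i}$, again with error $\lesssim\varepsilon_h$.

Lemma 2.1 extends this to ordered products of answer symbols. It also lets us move the product for Bob's answers to Bob's side. By (5), the vectors in the definition of $\operatorname{Loss}_h(\eta_h)$ are thus within total squared distance $\lesssim\varepsilon_h^2$ of those obtained by measuring the answer symbols. Hence $\operatorname{Loss}_h(\eta_h)\lesssim\varepsilon_h^2$, which proves (7).

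It remains to decouple the questions from the vector. For $\nu\in\{0,1\}^m$, put $X_\nu=\prod_jX_j^{\nu_j}$. Keep the $b_i$ and the tables, replace $Z_j$ by $(-1)^{\nu_j}Z_j$, and conjugate all cursors, answers and gates by $X_\nu$. Each relation without flips becomes its conjugate by $X_\nu$, up to $O(m)$ uses of the flip relations.

So the new strategy has defect $\lesssim\varepsilon$ for the relations without flips, which are the only ones used to prove (7). Applying (7) to it gives
$$\sum_{w,\rho}\operatorname{Loss}_{w,\rho\oplus\nu}(\eta_{w,\rho})\lesssim\varepsilon^2.$$
Average over $\nu$, apply (6), and use $\sum_\rho\|\eta_{w,\rho}\|^2=\mu(w)$. ∎

## 7. The main construction

Fix $d$. For an infinite binary sequence $\xi$, define $x(\xi)\in[0,1]^d$ by
$$x_i(\xi)=\sum_{k\ge1}2^{-k}\xi_{(k-1)d+i}.$$

**Theorem 7.1.** There are Bell functionals $\beta_1,\dots,\beta_d$ with the following property. For every efficient family $(G_w)$ there is a Bell functional $\Pi$ on the same measurements such that, for $t\in\{q,qc\}$:

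(a) If $G_w$ is $t$-perfect for every nonempty prefix $w$ of $\xi$, then some point of $\mathcal Q_t$ has $\Pi=0$ and $\beta=x(\xi)$.

(b) For every strategy of type $t$ there is a probability measure $\mu$ on sequences such that $|\beta_i-\mathbb E_\mu x_i|\le\Pi$ for all $i$, and
$$\sum_{|w|=k}\mu(w)\big(1-\omega_t(G_w)\big)\le\operatorname{poly}(k)\,\Pi\qquad\text{for all }k.$$
Here $\mu(w)$ is the probability of the prefix $w$, and the polynomial depends only on the family.

*Proof.* **A universal stream.** Let $\theta$ be a sum of five parameters. The stream has variables $b_k$, projections $P_e$, and operator variables $V_{i,k},D_e,Y_e$. It dovetails three tasks.

First, it prints the relations
$$r_{i,k}=V_{i,k}-\tfrac14\big(1-b_{(k-1)d+i}\big)-\tfrac12V_{i,k+1}.$$

Second, it prints the selector equations
$$D_0=1,\qquad D_{e+1}=D_e/2,\qquad D_{e+1}(1-P_e)=Y_e(\theta-D_e).$$

Third, enumerate the clocked polynomial-time descriptions of efficient families by $e=1,2,\dots$. For each $e$ and $k$, the stream prints $rP_e$ for every relation $r$ of that family's presentation $\mathsf S_k$. These presentations share the variables $b_i$ and no others.

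For fixed $e$, everything belonging to level $k$ is printed in time $\operatorname{poly}(k)$. Let $(S_1,\mathsf R_1)$ be the presentation given by Theorem 4.1.

**The multipliers.** Write the derivation of $\hat r_{i,k}$ as $\sum_{r\in\mathsf R_1}\sum_ju_jrv_j$. For each $r$, let $m_{i,r,k}=\sum_jv_ju_j$ be the sum over the terms that use $r$. These sums of monomials are computable in time $\operatorname{poly}(k)$.

Apply Corollary 4.2 to the finitely many series $\sum_k2^{-k}m_{i,r,k}$, obtaining elements $\hat M_{i,r}$. Let $(S_2,\mathsf R_2)$ be the union of all presentations built so far, and put
$$p_i=\hat V_{i,1}-2\sum_{r\in\mathsf R_1}r\,\hat M_{i,r}.$$
Proposition 5.2 gives Bell functionals $\beta_i$ and $\Pi_*$. None of this depends on the family.

For family number $e$, set
$$\Pi=C_e\big(\Pi_*+\Pi_{\theta-2^{-e}}\big),$$
where $C_e$ is a large integer.

**Proof of (b).** Let $\delta$ be the defect for $\mathsf R_2\cup\{\theta-2^{-e}\}$. Then $\delta^2\le\Pi/C_e$. Constants below may depend on $e$, but not on $C_e$ or on the strategy.

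The relations $r_{i,k}$ telescope to the norm-convergent identity
$$\hat V_{i,1}^A=\sum_k2^{-k}\,\frac{1-\hat b^A_{(k-1)d+i}}2+2\sum_k2^{-k}\hat r_{i,k}^A.$$
By Lemma 2.1(3),
$$\langle\hat r_{i,k}^A\rangle=\sum_r\langle(r\,m_{i,r,k})^A\rangle+O(\operatorname{poly}(k)\delta^2).$$
Sum this with weights $2^{-k}$. Replacing each resulting series by $\hat M_{i,r}$ costs $O(\delta^2)$, by Corollary 4.2 and $\|(r^*)^A\psi\|\le\delta$. The first-order terms cancel, leaving
$$\langle p_i^A\rangle=\sum_k2^{-k}\,\frac{1-\langle\hat b^A_{(k-1)d+i}\rangle}2+O(\delta^2).\tag{8}$$

For each variable $z$ of $\mathsf S_k$, round the unitaries $\hat z^A,\hat z^B$ to symmetries $\bar z^A,\bar z^B$. Use the function $\bar u=\operatorname{sgn}\operatorname{Re}u$, with $\operatorname{sgn}0=1$. On the unit circle,
$$|u-\bar u|\le|u^2-1|,\qquad|\operatorname{Re}u-\bar u|\le\tfrac14|u^2-1|^2.\tag{9}$$

The selector equations give $\|(1-\hat P_e)^A\psi\|=O(\delta)$. Thus, by Theorem 4.1, the relations of $\mathsf S_k$ and the relations $\hat z^2=1$ hold on $\psi$ up to $\operatorname{poly}(k)\delta$. By (9) and the telescoping in Lemma 2.1, the rounded operators form a strategy of type $t$ for $\mathsf S_k$, of defect at most $\operatorname{poly}(k)\delta$.

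Let $\mu$ be the law of the outcomes when $\bar b_1^A,\bar b_2^A,\dots$ are measured in order. Proposition 6.2(b) gives the second assertion of (b). Together with (9), it also gives
$$\operatorname{Re}\langle\hat b_k^A\rangle=\mathbb E_\mu(-1)^{\xi_k}+O(\operatorname{poly}(k)\delta^2).$$
Substituting in (8) yields $\beta_i=\mathbb E_\mu x_i+O(\Pi/C_e)$. Now take $C_e$ large.

**Proof of (a).** Set $\theta=2^{-e}$ and $b_k=(-1)^{\xi_k}$. Let the $V_{i,k}$ be the corresponding binary tails. Put $P_e=1$ and $P_{e'}=0$ for $e'\ne e$. The selector equations can be solved with contractions $Y_{e'}$, because $|2^{-e}-2^{-e'}|\ge2^{-e'-1}$.

Take the tensor product of the solutions of the $\mathsf S_k$ given by Proposition 6.2(a), and assign the variables of the other families arbitrarily. By Lemma 2.2, this solves the stream in an enlargement.

Theorem 4.1, Corollary 4.2 and Proposition 5.2 extend this solution to a standard strategy with $\Pi=0$. Its algebra is embeddable if $t=q$. By (8), it has $\beta=x(\xi)$. ∎

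## 8. Proofs of the main theorems

We use the following two results.

**Fact A** [JNVWY, §12]. For every c.e. set $W$ of strings there is an efficient family such that $G_w$ is $q$-perfect for $w\in W$, and $\omega_q(G_w)\le1/2$ for $w\notin W$.

The perfect strategies of [JNVWY] are finite-dimensional and "projective, consistent and commuting". Consistency makes the state a trace, which gives the form stated here.

**Fact B** ([Lin]; see also [AM, §3]). For every c.e. set $W\subset\mathbb N$ there is a computable sequence of synchronous games $H_e$ with the following properties. If $e\in W$, then $\omega_{qc}(H_e)\le1/2$. If $e\notin W$, there are projective measurements $(P^x_a)$ in a tracial algebra with $P^x_aP^y_b=0$ for all losing answers to questions that are asked together.

We also need to turn functionals into games. Write $\beta=c+\sum_{(i,j)\ne(0,0)}\beta_{ij}\langle A_iB_j\rangle$, and let $s$ be the sum of these $|\beta_{ij}|$. If
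$$s\le c\le1-s,\tag{10}$$
then $\beta$ is the winning probability of the following game.

- With probability $2|\beta_{ij}|$, ask $(i,j)$. Accept if the product of the $\pm1$ answers has the sign of $\beta_{ij}$. The answer to question $0$ is read as $+1$.
- With probability $c-s$, ask $(0,0)$ and accept.
- With the remaining probability, ask one additional question pair and reject.

### Proof of Theorem 2

After a rational translation and rescaling, we may assume $K\subset[0,1]^d$. For $|w|=dk$, put $x(w)=x(w000\dots)$. Call $w$ *good* if $x(w)$ has sup-norm distance less than $2^{1-k}$ from $K$. Call strings of all other lengths good.

The good strings form a c.e. set. Apply Fact A and Theorem 7.1.

Every $x\in K$ equals $x(\xi)$ for a sequence $\xi$ whose prefixes are all good. So $x$ is attained with $\Pi=0$.

Conversely, if all prefixes of $\xi$ are good, then $x(\xi)\in K$. If the first bad prefix has length $dk$, then $\operatorname{dist}(x(\xi),K)\le8\sqrt d\,2^{-k}$. By Theorem 7.1(b), the bad strings of length $dk$ have total probability at most $\operatorname{poly}(k)\Pi$. Since the distance to $K$ is a convex function,
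$$\operatorname{dist}(\beta,K)\le\sqrt d\,\Pi+\mathbb E_\mu\operatorname{dist}(x,K)\le\sqrt d\Big(1+8\sum_k2^{-k}\operatorname{poly}(k)\Big)\Pi.$$
This inequality passes to the closure $\mathcal Q_q$. Multiply $\Pi$ by a large integer. ∎

### Proof of Theorem 1

Only $(1)\Rightarrow(3)$ needs proof, and we may assume that $\alpha$ is irrational. Theorem 2 with $K=[0,\alpha]$ already gives a Bell functional of value $\alpha$. To satisfy (10), we need one whose nonconstant coefficients are small.

For $x\in[0,1)$ and $n\ge1$, let $y_1,y_2,y_3\in[0,1)$ be the first three blocks of $n$ binary digits of $x$, each read as a binary fraction. Put $y(n,x)=(2^{-n},y_1,y_2,y_3)$. Let $K\subset\mathbb R^6$ be the closed convex hull of the points
$$\big(\{2^{3n}x\},\ y(n,x),\ |y(n,x)|^2\big),\qquad n\ge1,\quad x\in[0,\alpha)\text{ dyadic},$$
where braces denote the fractional part. This set is enumerable, so Theorem 2 applies to it.

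Fix $n$ and put $y^*=y(n,\alpha)$. On the generating points $(\varphi,y,|y|^2)$, the expression
$$\ell_n=2^{-3n}\lfloor2^{3n}\alpha\rfloor+2^{-3n}\varphi-2^{2-n}|y-y^*|^2$$
is a rational affine function of the six coordinates.

If $y\ne y^*$, then $|y-y^*|\ge2^{-n-1}$, so $\ell_n\le\alpha$. If $y=y^*$, then $\ell_n$ equals the number $x$ that defines the point, and such $x$ come arbitrarily close to $\alpha$. Hence $\max_K\ell_n=\alpha$.

The linear part of $\ell_n$ has norm $O(2^{-n})$, and its constant term tends to $\alpha$. By Theorem 2, for a suitable rational $\lambda_n=O(2^{-n})$, the functional $\ell_n(\beta)-\lambda_n\Pi$ has quantum value exactly $\alpha$. The functionals $\beta$ and $\Pi$ do not depend on $n$, so (10) holds for large $n$. This gives a game with $N(6)+2$ questions. ∎

### Proof of Theorem 3(a)

We first modify $H_e$ so that its perfect strategies commute on the pairs that are asked. The new game $H'_e$ has the old questions $x$, and binary questions $(x,a)$ meaning "is your answer to $x$ equal to $a$?". Its tests are:

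- consistency on the pairs $(x,(x,a))$, $((x,a),x)$ and $((x,a),(x,a))$;
- "not both yes" on the pair $((x,a),(y,b))$, for every losing combination of $H_e$.

If there are $T$ tests, give each a dyadic probability of at least $1/(2T)$.

If $e\notin W$, then $H'_e$ is $qc$-perfect, because orthogonal projections commute.

Suppose a strategy loses $H'_e$ with probability $\varepsilon$. For a losing combination of $H_e$, four consistency tests and one exclusion test give $\|A^x_aB^y_b\psi\|\le5\sqrt{2T\varepsilon}$. Hence for $e\in W$ we have $\omega_{qc}(H'_e)\le1-g_e$, where $g_e>0$ is computable from $e$.

Run an algorithm that prints the full description of each $H'_e$ in turn, and waits at least $2+1/g_e$ steps after each. Let $n_e$ be the time at which stage $e$ ends. Define $G_w$ as follows:

- if $w$ ends in $0$, the referee always accepts;
- if $w$ ends in $1$ and $|w|=n_e$, the referee plays $H'_e$;
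- otherwise the referee always rejects.

This family is efficient. Put $I=\{n_e:e\notin W\}$ and $v=\sum_{k\in I}2^{-k}$, and apply Theorem 7.1 with $d=1$.

By part (a), the value $\beta_1=v$ is attained with $\Pi=0$. If $k\notin I$, every $w$ of length $k$ that ends in $1$ has $1-\omega_{qc}(G_w)\ge1/k$. So part (b) gives $\mu(\xi_k=1)\le\operatorname{poly}(k)\Pi$.

Summing with weights $2^{-k}$, we get $\beta_1\le v+C\Pi$ for some integer $C$. Hence $\omega_{qc}(\beta_1-C\Pi)=v$. A rational affine rescaling gives (10). Since the $n_e$ are computable and at least two apart, $v$ is Turing equivalent to $W$. ∎

### Proof of Theorem 3(b)

By [PNA, Theorem 1], $p^\star$ is an increasing limit of values of explicit semidefinite programs. So it is left-c.e.

Conversely, after a translation, let $\alpha\in(0,1)$ be the limit of a computable increasing sequence of positive dyadic rationals $\alpha_n$. Let $\theta$ be a sum of five parameters, and let each $Y_n$ be a sum of five variables. Consider the stream that prints $\theta-\alpha_n=Y_n^2$ for all $n$, building each $\alpha_n$ by halving and adding.

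Apply Theorem 4.1. Minimize $\langle\phi,\theta\phi\rangle$ over self-adjoint $s\in S'$, subject to $s^2=1$ and $-r^*r\succeq0$ for $r\in\mathsf R$. This problem is Archimedean.

By Theorem 4.1(b), every feasible point has $\theta\succeq\alpha_n$ for all $n$. By Lemma 2.2 and Theorem 4.1(a), the value $\theta=\alpha$ is feasible. So $p^\star=\alpha$. ∎

### What remains open

I have not estimated $N$. I have also not proved that every right-c.e. number in $[0,1]$ is the commuting value of a game. The same method would prove this given a version of Fact B for efficient families whose perfect strategies commute on all pairs of questions that are asked.

## References

- [AM] J. Arulseelan, A. Manzoor, *The universal theory of locally universal tracial von Neumann algebras is not computable*, arXiv:2508.21709.
- [BDJ] N. Brown, K. Dykema, K. Jung, *Free entropy dimension in amalgamated free products*, Proc. London Math. Soc. 97 (2008).
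- [BORS] J.-C. Birget, A. Ol'shanskii, E. Rips, M. Sapir, *Isoperimetric functions of groups and computational complexity of the word problem*, Ann. of Math. 156 (2002).
- [Cha] A. Chaturvedi, *No finite NPA level characterizes the complete quantum set in the simplest Bell scenario*, arXiv:2607.14569.
- [DG] G. Di Pillo, L. Grippo, *A new class of augmented Lagrangians in nonlinear programming*, SIAM J. Control Optim. 17 (1979).
- [DLTW] A. Doherty, Y.-C. Liang, B. Toner, S. Wehner, *The quantum moment problem and bounds on entangled multi-prover games*, CCC 2008.
- [DPP] K. Dykema, V. Paulsen, J. Prakash, *Non-closure of the set of quantum correlations via graphs*, Comm. Math. Phys. 365 (2019).
- [F+] M. Fanizza et al., *The NPA hierarchy does not always attain the commuting operator value*, arXiv:2510.04943.
- [FMS] H. Fu, C. Miller, W. Slofstra, *The membership problem for constant-sized quantum correlations is undecidable*, arXiv:2101.11087.
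- [GJL] M. Gao, Z. Ji, C. Liu, *Quantum behaviors are not semialgebraic*, arXiv:2609.18865.
- [GYZ] M. Gao, T. Yu, L. Zhi, *Separating quantum models in the synchronous Tsirelson problem*, arXiv:2612.09484.
- [Hig] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. A 262 (1961).
- [HM] M. Hochman, T. Meyerovitch, *A characterization of the entropies of multidimensional shifts of finite type*, Ann. of Math. 171 (2010).
- [JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, $\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.
- [KRS] S. Kruglyak, V. Rabanovich, Yu. Samoilenko, *On sums of projections*, Funct. Anal. Appl. 36 (2002).
- [Lin] J. Lin, $\mathrm{MIP}^{co}=\mathrm{coRE}$, arXiv:2510.07162.
- [MNY] H. Mousavi, S. S. Nezhadi, H. Yuen, *Nonlocal games, compression theorems, and the arithmetical hierarchy*, arXiv:2110.04651.
- [MSZ] A. Mehta, W. Slofstra, Y. Zhao, *Positivity is undecidable in tensor products of free algebras*, arXiv:2312.05617.
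- [NPA] M. Navascués, S. Pironio, A. Acín, *A convergent hierarchy of semidefinite programs characterizing the set of quantum correlations*, New J. Phys. 10 (2008).
- [Pak] A. Pakhunov, *No finite level of the NPA hierarchy is exact for the doubly-tilted CHSH functional near the critical tilt*, arXiv:2607.13762.
- [PNA] S. Pironio, M. Navascués, A. Acín, *Convergent relaxations of polynomial optimization problems with noncommuting variables*, SIAM J. Optim. 20 (2010).
- [Slo] W. Slofstra, *The set of quantum correlations is not closed*, Forum Math. Pi 7 (2019).
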